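\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofof}[1]{\par\medskip\noindent{\bf Proof of #1:}}{\hfill$\square$\par\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\err}{Err}

\title{Sparse FFT for General Signals at the Cost of\\ a Dense Transform of $O(k\log n)$ Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Sparse FFT problem asks for a near-best $k$-sparse approximation to the spectrum of a signal of length $n$. It can be solved from $O(k\log n)$ samples in $O(k\log^{4+\delta}n)$ time [Kapralov, FOCS'17]. The best runtime for general (noisy) signals is $O(k\log n\log(n/k))$, due to Hassanieh, Indyk, Katabi and Price [STOC'12], who asked whether $O(k\log n)$ time is possible.

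We reduce the problem to dense Fourier transforms of total length $O(k\log n)$. The reduction takes $O(k\log n)$ adaptive samples, and the transforms need only $O(\log R+\log\log n)$ bits of accuracy, where $R\le n^{O(1)}$ is the signal to noise ratio.

On a word RAM with $\Omega(\log^2 n)$-bit words, our algorithm runs in $O(k\log n)$ time for all $k$ and $R$. With $\Theta(\log n)$-bit words it runs in $O(k\log n)$ time when $k,R\le 2^{\sqrt{\log n}}$, and in $O(k\log n\log\log n)$ time for all $k$ when $R$ is polylogarithmic. Combined with recent work on integer multiplication, the reduction gives $O(k\log^{2-c}n)$ time for all $k$ and $R$, where $c>0$ is a small absolute constant.
\end{abstract}

\section{Introduction}

Many signals have most of their energy on a few Fourier coefficients. Compressed sensing~\cite{CT06} shows that such signals are determined by few samples. Sparse FFT algorithms, starting with~\cite{GL89,Man95,GGIMS02,GMS05}, also find the dominant coefficients in sublinear time. The two resources of interest are samples and runtime, and the natural target for both is $O(k\log n)$.

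Following Kapralov~\cite{Kap17}, we recover a vector $x\in\C^n$ from its Fourier transform $\wh x$, with $n$ a power of two. Let $\err_k(x)$ be the $\ell_2$ distance from $x$ to the set of $k$-sparse vectors. As in~\cite{IK14,Kap16,Kap17}, the algorithm is given a noise level $\mu>0$ and a bound $R$ on the signal to noise ratio (SNR):
\begin{equation}\label{eq:promise}
\err_k^2(x)\le k\mu^2,\qquad \|x\|_2^2\le R^2k\mu^2,\qquad 2\le R\le n^{O(1)}.
\end{equation}
For an arbitrary fixed $\eps>0$ it must output, with probability at least $9/10$, an $O(k)$-sparse vector $\chi$ with
\begin{equation}\label{eq:goal}
\|x-\chi\|_2^2\le \err_k^2(x)+\eps k\mu^2.
\end{equation}
We call this the {\em Sparse FFT problem}. When $k\mu^2=O(\err_k^2(x))$, \eqref{eq:goal} is the $\ell_2/\ell_2$ guarantee with factor $1+O(\eps)$.

\paragraph{Previous work.} Hassanieh, Indyk, Katabi and Price~\cite{HIKP12} gave an algorithm using $O(k\log n\log(n/k))$ samples and time; it does not need to know $\mu$. Later work reduced the number of samples but did not improve the runtime. Indyk, Kapralov and Price~\cite{IKP14} came within $(\log\log n)^{O(1)}$ factors of $k\log n$ samples and $k\log^2n$ time. Indyk and Kapralov~\cite{IK14} used $O(k\log n)$ samples and $n\log^{O(1)}n$ time. Kapralov~\cite{Kap17} used $O(k\log n)$ samples and $O(k\log^{4+\delta}n)$ time.

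Non-adaptive algorithms need $\Omega(k\log(n/k))$ samples~\cite{DIPW10}, and adaptive ones need $\Omega(k\log(n/k)/\log\log n)$~\cite{HIKP12}. A runtime of $O(k\log n)$ is known for exactly sparse signals~\cite{HIKP12}, and for general signals if arbitrary linear measurements are allowed~\cite{FN25}. Achieving it for general signals from Fourier samples was posed as an open problem in~\cite{HIKP12}. Bringmann, Fischer and Nakos~\cite{BFN21} also asked whether sparse and dense Fourier transforms can be related by reductions.

\paragraph{Our results: runtime.} We work on a word RAM with $w\ge\log n$ bits per word (see Section~\ref{sec:model}). Throughout the paper logarithms are binary and
$$
b:=\log(R\log n).
$$

\begin{theorem}\label{thm:main}
The Sparse FFT problem can be solved with $O(k\log n)$ samples in time
$$
O\Big(k\log n\cdot\Big(1+\frac{b\,(b+\log k)}{w}\Big)\Big).
$$
\end{theorem}

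The runtime is $O(k\log n)$, that is, constant time per sample, in each of the following cases:
\begin{itemize}
\item $w=\Omega(\log^2 n)$, for all $k$ and all $R\le n^{O(1)}$;
\item $w=\Theta(\log n)$ and $k,R\le 2^{\sqrt{\log n}}$;
\item $w=\Theta(\log n)$, $R\le\log^{O(1)}n$ and $k\le n^{1/\log\log n}$.
\end{itemize}
For $w=\Theta(\log n)$ and $R\le\log^{O(1)}n$ it is $O(k\log n\log\log n)$ for every $k$.

\paragraph{Our results: reduction to dense transforms.} Theorem~\ref{thm:main} uses word-level parallelism. The reduction behind it does not.

\begin{theorem}\label{thm:reduction}
The Sparse FFT problem can be solved with $O(k\log n)$ samples, $O(k\log n\log^4b)$ operations on $O(\log n)$-bit numbers, and calls to a dense Fourier transform. The calls have total length $O(k\log n)$. Each has length $O(k\log R)$ and tolerates relative $\ell_2$ error $2^{-\Theta(b)}$.
\end{theorem}

Since $\log b=O(\log\log n)$, any improvement to the dense transform carries over to Sparse FFT, down to $(\log\log n)^{4}$ operations per sample. OpenAI~\cite{OAI26} recently showed that a multitape Turing machine can multiply $N$-bit integers in $O(N\log^{1-\kappa}N)$ steps, with $\kappa=2^{-182}$. We use this result only for the second bound below, which holds for any $\kappa\in(0,1)$ for which such a machine exists.

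\begin{theorem}\label{thm:all}
For every $w\ge\log n$, the Sparse FFT problem can be solved with $O(k\log n)$ samples in time
$$
O\Big(\min\big\{\,k\log k\log R+k\log n\,(\log\log n)^4,\ \ k\log^{2-\kappa/2}n\,\big\}\Big).
$$
\end{theorem}

To our knowledge this is the first $o(k\log^2n)$ bound valid for all $k$ and all signals of polynomial SNR.

Our results have two limitations. First, unlike in~\cite{Kap17}, the sampling is adaptive, so for $k\le n^{1-\Omega(1)}$ the known lower bound matches $O(k\log n)$ only up to a factor of $\log\log n$. Second, we do not obtain $O(k\log n)$ time for all parameters when $w=\Theta(\log n)$. If both $k$ and $R$ are $n^{\Omega(1)}$, the saving at this word size is only a small power of $\log n$.

\paragraph{A natural approach and why it fails.} One could try to plug a faster dense transform into an existing algorithm. The algorithm of~\cite{HIKP12} reads $k\log n\log(n/k)$ samples, so this cannot help it. The algorithm of~\cite{Kap17} reads few samples, but it reduces the SNR by a constant factor at a time and so processes them $\Theta(\log R)$ times.

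The closest starting point is~\cite{IKP14}, from which we take the idea of reducing the SNR by a constant power in each stage. At SNR $P$ a filter with $B$ buckets needs $B\log P$ samples, and each measurement reveals $\log P$ bits of a location. Thus each of the $\log\log R$ stages costs $B\log n$ samples, with $B\approx k$. There is also a larger cost. The last stages take $\log n$ measurements, and the large coefficients found earlier must be subtracted from every one of them to high accuracy. The standard method spends $\log R$ operations per coefficient and measurement, or $k\log n\log R$ in all, outside the dense transforms.

\paragraph{Our techniques: paying for each location a constant number of times.} Estimation is cheaper than location. We therefore begin each stage by re-estimating the known coefficients until few of them can disturb the search. The number of buckets needed for location is then governed by the coefficients of $x$ whose magnitude is polynomially related to the current SNR. Every coefficient has this property in only $O(1)$ stages, so the numbers of buckets sum to $O(k)$. We find the right number by doubling, using a cheap test of the residual. A related charging argument, for thresholds that decrease by constant factors, appears in~\cite{CL26}. Our analysis uses one family of potentials, the {\em truncated energies} $\sum_f\min(\theta^2,|z_f|^2)$, which control the sparsity and the energy of the residual together.

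\paragraph{Our techniques: subtraction and low precision.} We subtract known coefficients by Gaussian gridding~\cite{DR93}. The factorization of the Gaussian used by Greengard and Lee~\cite{GL04} turns gridding into small power sum problems, which can be solved by fast polynomial arithmetic or by packing. We then show that the whole algorithm tolerates numerical errors that are bounded only in $\ell_2$ and may be correlated with the hashing. As a result $O(b)$ bits of precision suffice even when $b\ll\log k$. Packing small numbers into a word is a classical device~\cite{FW93}, and has been applied to convolution over small fields~\cite{Ind98}.

\paragraph{Significance for future work.} For $w=\Theta(\log n)$, Theorem~\ref{thm:reduction} leaves the dense transform as the only obstacle to a runtime of $k\log n(\log\log n)^{O(1)}$. Conversely, a lower bound of $k\log^{1+\Omega(1)}n$ for Sparse FFT would imply a superlinear lower bound for the dense transform.

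\paragraph{Organization.} Section~\ref{sec:prelim} introduces hashing, and Section~\ref{sec:update} analyzes one round of location and estimation. Section~\ref{sec:snr} shows how to reduce the SNR by a constant power. Section~\ref{sec:recovery} gives the full algorithm. Section~\ref{sec:impl} implements the numerical primitives and proves the three theorems. Two auxiliary proofs are in the appendices.

\section{Preliminaries and basic notation}\label{sec:prelim}

We index vectors by $\Z_n$, assume $n\ge4$, and scale so that $\mu=1$. Let $\ee(\alpha)=e^{2\pi i\alpha}$ and $\omega=\ee(1/n)$, and let $|\alpha|_\circ$ be the distance from $\alpha$ to the nearest integer. We write
$$
\wh x(t)=\sum_{f\in\Z_n}x_f\,\omega^{ft}\qquad(t\in\Z),
$$
which differs from the unitary transform by a scaling and a reflection. The norm $\|\cdot\|$ is the $\ell_2$ norm, $z_K$ is the restriction of $z$ to $K$, and $\bar K=\Z_n\setminus K$.

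The algorithm keeps its current approximation $\chi$ in a hash table, and $z=x-\chi$ always denotes the residual. The letter $C$ denotes absolute constants that may change from line to line. Constants in $O(\cdot)$ may also depend on $\eps$ and on the exponent in $R\le n^{O(1)}$.

\subsection{Model of computation}\label{sec:model}

Addition, multiplication, shifts and Boolean operations on words take unit time. A {\em short number} is a fixed point number with $O(\log n)$ bits, and a sample is delivered as a short number. As is customary in this area, drawing a random short number, and evaluating an arithmetic operation or an elementary function ($\exp$, $\log$, $\sin$, $\arg$) on short numbers, take constant time. We never need these functions to more than $O(\log n)$ bits.

Short numbers are kept to absolute accuracy $n^{-c}$ for a sufficiently large constant $c$. All our formulas amplify such errors by at most a fixed polynomial in $n$, and all our bounds have at least inverse polynomial slack, so we omit these errors. Errors from arithmetic with $O(b)$ bits are tracked explicitly.

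Fix a power of two $p=\Theta(b)$ with $p/b$ sufficiently large. A {\em dense transform} of length $M$, a power of two, takes $a\in\C^M$ and returns its length $M$ Fourier transform with relative $\ell_2$ error at most $2^{-p}$.

\subsection{Filters, hashing and pseudorandom permutations}

We use a version of the flat filter of~\cite{HIKP12} whose leakage decays with distance. The proof is in Appendix~\ref{app:filter}.

\begin{lemma}[Filter with $B$ buckets and sharpness $F$]\label{lm:filter}
For integers $B\ge4$ and $F\ge1$ there are an integer $W=\Theta(FB)$ and real numbers $g_t$, $|t|\le W$, each computable in constant time, such that $|g_t|\le2/B$ and $G(\alpha)=\sum_tg_t\ee(t\alpha)$ satisfies:
\begin{description}
\item[(1)] $|G(\alpha)|\le2$ for all $\alpha$;
\item[(2)] $|G(\alpha)-1|\le2^{-F}$ if $|\alpha|_\circ\le1/(2B)$;
\item[(3)] $|G(\alpha)|\le2^{-F}/(B|\alpha|_\circ)$ if $|\alpha|_\circ\ge1/B$.
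\end{description}
\end{lemma}

\begin{lemma}[\cite{HIKP12}, Section 2]\label{lm:pair}
If $\sigma$ is a uniformly random odd element of $\Z_n$ and $f\ne f'$, then $\Pr[\,|\sigma(f-f')/n|_\circ\le\alpha\,]\le4\alpha$ for every $\alpha>0$.
\end{lemma}

Given $\sigma$ and $B$, the {\em bucket} $h(f)\in\Z_B$ of $f$ is the integer nearest to $B\sigma f/n$, taken modulo $B$.

\subsection{Measurements, truncated energy and basic bounds}

The {\em measurement} of $z$ at shift $\tau\in\Z_n$ is the vector $u\in\C^B$ given by
\begin{equation}\label{eq:u}
u_j=\sum_{|t|\le W}g_t\,\wh z(\tau+\sigma t)\,\ee(-jt/B)=\sum_fz_f\,\omega^{f\tau}\,G(\sigma f/n-j/B).
\end{equation}
For each $f$ we can write
\begin{equation}\label{eq:xi}
u_{h(f)}\,\omega^{-f\tau}=\gamma_fz_f+\xi_f(\tau),
\end{equation}
where $\gamma_f=G(\sigma f/n-h(f)/B)$ satisfies $|\gamma_f-1|\le2^{-F}$. For uniform $\tau$, orthogonality of characters gives
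$$
\E_\tau|\xi_f(\tau)|^2=V_f:=\sum_{f'\ne f}|z_{f'}|^2\,|G(\sigma f'/n-h(f)/B)|^2 .
$$

\begin{definition}[Truncated energy and leakage]
For $\theta\in(0,\infty]$ let
$$
\Phi_\theta(z)=\sum_f\min(\theta^2,|z_f|^2),\qquad\lambda_F(z)=4^{-F}(\|z\|^2+k).
$$
\end{definition}

One can think of $\Phi_\theta(z)/\theta^2$ as the sparsity of $z$ at threshold $\theta$. This ratio is non-increasing in $\theta$, and $\Phi_\infty(z)=\|z\|^2$.

We access $\wh x$ only through the procedure \textsc{HashToBins}. A call specifies $\chi$, $B$, $F$ and $\ell$ shifts, each uniformly distributed in $\Z_n$. The shifts may depend on each other. The procedure draws one fresh uniform odd $\sigma$ and uses it for all of them. In all our calls $B\ge4$ is a power of two and
\begin{equation}\label{eq:admissible}
\|\chi\|_0=O(k),\quad\|\chi\|_\infty\le R\sqrt k,\quad B\ge k/R^4,\quad F=O(\log R),\quad FB=O(k\log R).
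\end{equation}
The {\em load} of the call is $\ell(FB+k)$. The next lemma is proved in Section~\ref{sec:impl}.

\begin{lemma}\label{lm:hash}
A call to \textsc{HashToBins} of load $m$ reads $O(m)$ samples. For each shift it returns $\tilde u=u+\Delta$ with
$$
\E_{\sigma,\tau}\|\Delta\|^2\le\lambda_F(z)/\log n .
$$
It performs at most $2\ell$ dense transforms, each of length $O(FB+k)$. The remaining work can be done in time {\bf (i)} $O(m\log^4b)$ using only short numbers, or {\bf (ii)} $O(m(1+b^2/w)+k\log b)$.
\end{lemma}

\begin{lemma}\label{lm:basic}
Let $\theta\in(0,\infty]$ and $Q=\Phi_\theta(z)+\lambda_F(z)$. Then {\bf (1)} $\E_\sigma\min(\theta^2,V_f)\le CQ/B$ for every $f$, and {\bf (2)} $\E\,\Phi_\theta(\tilde u)\le CQ$.
\end{lemma}

\begin{proof}
The function $a\mapsto\min(\theta^2,a)$ is concave and subadditive on $[0,\infty)$.

For {\bf (1)}, consider the term of $V_f$ indexed by $f'$, and let $d=|\sigma(f-f')/n|_\circ$. The event $d<2/B$ has probability at most $8/B$, and on it the term is at most $4|z_{f'}|^2$. Otherwise $|\sigma f'/n-h(f)/B|_\circ\ge3d/4\ge1/B$, so the term is at most $2\cdot4^{-F}|z_{f'}|^2(Bd)^{-2}$. Applying Lemma~\ref{lm:pair} to dyadic ranges gives $\E[\mathbf 1_{d\ge2/B}(Bd)^{-2}]\le8/B$. Summing over $f'$ proves {\bf (1)}.

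For {\bf (2)}, we have $\E_\tau|u_j|^2=\sum_f|z_f|^2|G(\sigma f/n-j/B)|^2$. For each $f$, at most two indices $j$ satisfy $|\sigma f/n-j/B|_\circ<1/B$, and the values of $|G|^2$ at the other indices sum to at most $C4^{-F}$. Jensen's inequality and subadditivity give $\E\,\Phi_\theta(u)\le CQ$. Finally, $\Phi_\theta(\tilde u)\le2\Phi_\theta(u)+2\|\Delta\|^2$.
\end{proof}

\section{Estimation and location}\label{sec:update}

The procedure \textsc{Update}$(\chi,B,F,S,\theta)$ computes a list $L=\textsc{Locate}(\chi,B,F,S,\theta)$ and then runs \textsc{Estimate}$(\chi,L,B,F)$. Both subroutines are defined below. The main result of this section is that \textsc{Update} contracts every truncated energy of the residual, apart from the contribution of small coordinates.

\begin{lemma}\label{lm:update}
Let $S$ be a power of two with $2^{32}\le S\le n^{O(1)}$. Let $\theta,s>0$ satisfy $\Phi_\theta(z)+\lambda_F(z)\le2s\theta^2$, and let $A=\{f:|z_f|\ge S^3\theta\}$. For every $\theta'\in(0,\infty]$, the residual $z'$ after \textsc{Update} satisfies $\Phi_{\theta'}(z')\le\|z_{\bar A}\|^2+X$ for a random variable $X\ge0$ with
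$$
\E X\le C\Big(\frac sB+\frac1S\Big)\Phi_{\theta'}(z)+CS^4\lambda_F(z).
$$
On any input, \textsc{Update} adds at most $B$ elements to $\supp\chi$ and makes two calls to \textsc{HashToBins}. Their total load, and the expected time spent outside them, are $O((FB+k)\log n/\log S)$.
\end{lemma}

\subsection{Estimation}

\textsc{Estimate}$(\chi,K,B,F)$ takes one measurement, at a uniform shift $\tau$. For each $f\in K$ whose bucket contains no other element of $K$ it sets $v_f=\tilde u_{h(f)}\omega^{-f\tau}$. All other entries of $v$ are zero. It adds $v$ to $\chi$ and projects each entry of $\chi$ onto the disc of radius $R\sqrt k$. Since $\|x\|_\infty\le R\sqrt k$, the projection does not increase any $|z_f|$.

\begin{lemma}\label{lm:est}
If $|K|\le B$, then for every $\theta\in(0,\infty]$
$$
\E\,\Phi_\theta(z_K-v)\le C\frac{|K|}{B}\Phi_\theta(z)+C\lambda_F(z).
$$
Moreover $\|v\|\le\|\tilde u\|$.
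\end{lemma}

\begin{proof}
An element $f\in K$ shares its bucket with another element of $K$ with probability at most $4|K|/B$, and it then contributes $\min(\theta^2,|z_f|^2)$. Otherwise, by~\eqref{eq:xi}, it contributes at most
$$
3\cdot4^{-F}|z_f|^2+3\min(\theta^2,|\xi_f(\tau)|^2)+3|\Delta_{h(f)}|^2 .
$$
The first terms sum to at most $3\lambda_F(z)$. We bound the second terms by Jensen's inequality and Lemma~\ref{lm:basic}, {\bf (1)}. These elements occupy distinct buckets, so the third terms sum to at most $3\|\Delta\|^2$. For the same reason $\|v\|\le\|\tilde u\|$.
\end{proof}

\subsection{Location}

As in~\cite{HIKP12,Kap16}, we read the index of a coefficient in blocks of bits. To spend only constant time per bucket and measurement we use the following code, constructed in Appendix~\ref{app:code}.

\begin{lemma}\label{lm:code}
Let $S\ge2^{32}$ and $D\ge2$ be powers of two. There are integers $\beta_1,\dots,\beta_a$, with $S^a\ge D$ and $a\le C\lceil\log D/\log S\rceil$, and a decoder running in $O(a)$ time with the following property. Given reals $y_1,\dots,y_a$, it returns $r\in\Z_D$ whenever fewer than $a/8$ indices $i$ violate $|y_i-\beta_ir/D|_\circ\le3/S^2$. The construction takes constant time if $D\le S$, and expected time $O(D^C)$ otherwise.
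\end{lemma}

Let $\nu=\log n$, $d=\min\{\nu,\max\{\log S,\lceil c_0\log\nu\rceil\}\}$ and $D=2^d$. The absolute constant $c_0\in(0,1)$ is chosen so small that the code is built in expected time $O(\sqrt\nu)$. Note that $D\ge\nu^{c_0}$.

We cover the $\nu$ bit positions by $\lceil\nu/d\rceil$ blocks of length $d$. They start at positions $e=0,d,2d,\dots$, except that the last one starts at $\nu-d$. Suppose that $f_0=f\bmod2^e$ is known, and let $r=\lfloor f/2^e\rfloor\bmod D$ be the next block. For $\delta=\beta n/(2^eD)$ we have
$$
\omega^{f\delta}=\omega^{f_0\delta}\,\ee(\beta r/D).
$$
An {\em observation} with multiplier $\beta$ uses the shifts $\tau$ and $\tau+\delta$ for a fresh uniform $\tau$. Its value in bucket $j$ is
$$
y=\frac1{2\pi}\arg\Big(\omega^{-f_0\delta}\,\tilde u_j(\tau+\delta)\,\overline{\tilde u_j(\tau)}\Big).
$$
An {\em attempt} makes one observation for each of $\beta_1,\dots,\beta_a$ and runs the decoder. A block is read by taking the majority of $C_0$ attempts, where $C_0$ is a large absolute constant.

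\textsc{Locate} uses these shifts and one more uniform shift $\tau_0$. It decodes an index from every bucket $j$ with $|\tilde u_j(\tau_0)|\ge\theta$, and returns the set $L$ of these indices. The shifts depend neither on the bucket nor on $f_0$. Hence one call to \textsc{HashToBins}, with $O(\log n/\log S)$ shifts, provides all the measurements.

\begin{lemma}\label{lm:loc}
Under the assumptions of Lemma~\ref{lm:update}, $\E|L|\le Cs$ and
$$
\E\,\Phi_{\theta'}(z_{A\setminus L})\le C(s/B+1/S)\,\Phi_{\theta'}(z)+CS^4\lambda_F(z).
$$
\end{lemma}

\begin{proof}
We have $|L|\le\Phi_\theta(\tilde u(\tau_0))/\theta^2$, so the first claim follows from Lemma~\ref{lm:basic}, {\bf (2)}. For the second, fix $f\in A$ and consider three bad events.

{\bf (a)} $V_f>\theta^2$. By Lemma~\ref{lm:basic}, {\bf (1)}, this has probability at most $Cs/B$.

{\bf (b)} Call a shift $\tau$ noisy if $|\xi_f(\tau)|>S\theta$, and call an attempt noisy if at least $a/8$ of its observations use a noisy shift. Event {\bf (b)} is that {\bf (a)} does not occur, and either $\tau_0$ is noisy or at least half of the attempts for some block are noisy.

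Condition on a value of $\sigma$ with $V_f\le\theta^2$. Each observation uses a noisy shift with probability at most $2/S^2$, independently of the others. Let $U=\max(S,D)$. An attempt is noisy with probability at most $2^a(2/S^2)^{a/8}\le S^{-a/8}\le U^{-1/8}$. Half of the attempts for a given block are noisy with probability at most
$$
2^{C_0}U^{-C_0/16}\le U^{-C_0/32}\le1/(S\nu),
$$
since $U\ge\max(S,\nu^{c_0})$ and $C_0$ is large. Thus {\bf (b)} has probability at most $2/S$.

{\bf (c)} Event {\bf (a)} does not occur, and $|\Delta_{h(f)}|>|z_f|/S^2$ at some shift. Here we use a deterministic charging argument. Elements of $A$ for which {\bf (a)} does not occur lie in distinct buckets, because a second element of $A$ in bucket $h(f)$ would force $V_f\ge S^6\theta^2/4$. So the elements for which {\bf (c)} occurs have total energy at most $S^4\sum_\tau\|\Delta(\tau)\|^2$, where $\tau$ ranges over the at most $C\log n$ shifts. By Lemma~\ref{lm:hash}, this has expectation at most $CS^4\lambda_F(z)$.

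Suppose that none of the three events occurs. At a shift that is not noisy, \eqref{eq:xi} gives $\tilde u_{h(f)}(\tau)=\gamma_fz_f\omega^{f\tau}(1+\zeta)$ with $|\zeta|\le4/S^2$. In particular bucket $h(f)$ is decoded. If the earlier blocks were read correctly, every observation without a noisy shift satisfies $|y-\beta r/D|_\circ\le2/S^2$, so every attempt that is not noisy returns $r$. By induction over the blocks, $f\in L$. Summing the contributions of the three events over $f\in A$ completes the proof.
\end{proof}

\begin{proofof}{Lemma~\ref{lm:update}}
The vectors $z'$ and $z$ agree outside $L$, so we may take $X=\Phi_{\theta'}(z_{A\setminus L})+\Phi_{\theta'}(z'_L)$. Lemma~\ref{lm:loc} bounds the first term. For the second, apply Lemma~\ref{lm:est} conditionally on $L$, and use $|L|\le B$ and $\E|L|\le Cs$. The bounds on load and time follow from the number of shifts and Lemma~\ref{lm:code}.
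\end{proofof}

\section{Signal to noise ratio reduction}\label{sec:snr}

Let $P_*$ be a sufficiently large absolute constant, and let $s_{\max}=2\cdot10^4k$. In this section
$$
P_*<P\le R^2,\qquad k/\log P\le s\le s_{\max},\qquad\theta_0=P^{1/4},\qquad F=\lceil2\log P\rceil,\qquad P'=P^{1-1/800}.
$$
We say that $\chi$ is {\em $P$-good} if $\|\chi\|_0\le k$, $\|\chi\|_\infty\le R\sqrt k$ and $\|x-\chi\|^2\le Pk$. Algorithm~\ref{alg:trial} tries to turn a $P$-good vector into a $P'$-good one. It works on a copy of $\chi$. The parameter $s$ is a guess for the number of coefficients that have to be located.

\begin{algorithm}[h]
\caption{\textsc{Trial}$(\chi,P,s)$}\label{alg:trial}
\begin{algorithmic}[1]
\State $K\gets\supp\chi$; $B\gets$ a power of two with $B=\Theta(k)$ and $B/k$ sufficiently large
\State Run \textsc{Estimate}$(\chi,K,B,F)$ a total of $r=\lceil\log(1+k/s)\rceil+12$ times
\State Run \textsc{Reduce}$(\chi,P,s)$ \Comment{Section~\ref{sec:reduce}}
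\State Keep only the $k$ largest entries of $\chi$
\State $F'\gets\lceil\sqrt{\log P}\rceil$; $B'\gets$ the least power of two that is at least $4kF'$
\State Take one measurement $\tilde u$ of $x-\chi$ with $B'$ buckets and sharpness $F'$
\State \textbf{accept} and return $\chi$ if $\|\tilde u\|^2\le P'k/16$; otherwise \textbf{reject}
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lm:trial}
Let $\chi$ be $P$-good with support $K$, and let $s^*=\Phi_{\theta_0}(x_{\bar K})/\theta_0^2$.
\begin{description}
\item[(1)] If $s\ge10^4s^*$, then \textsc{Trial} accepts with probability at least $9/10$.
\item[(2)] For every $s$, it accepts a vector that is not $P'$-good with probability at most $C/\sqrt{\log P}$.
\item[(3)] It makes $O(\log\log P)$ calls to \textsc{HashToBins}. Their total load, and the expected time outside them, are
$$
O\Big(s\log n+\frac{k\log n}{\sqrt{\log P}}+k\log P\cdot\log(2+k/s)\Big).
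$$
\end{description}
\end{lemma}

\subsection{Reducing the energy of a sparse residual}\label{sec:reduce}

Let $\Gamma=P^{1/400}$, and let $\Lambda_0$ be a large absolute constant, fixed before $P_*$. Put $s_0=s$ and define
$$
\Lambda_{t+1}=\Lambda_t^{5/4},\qquad s_{t+1}=s_t/\Lambda_t,\qquad\theta_{t+1}=S_t^4\theta_t,
$$
where $S_t$ is the least power of two that is at least $\Lambda_t^2\Gamma^{1/(t+1)^2}$. Let $B_t$ be the least power of two that is at least $\Lambda_t^2s_t$, and let $T$ be the least integer with $\Lambda_{T-1}\ge\Gamma$. The procedure \textsc{Reduce}$(\chi,P,s)$ runs \textsc{Update}$(\chi,B_t,F,S_t,\theta_t)$ for $t=0,\dots,T-1$, stopping before round $t$ if $s_t<1$.

\begin{lemma}\label{lm:reduce}
Suppose that $\Phi_{\theta_0}(z)\le s\theta_0^2$ and $\|z\|^2\le3000Pk$. Then with probability at least $0.99$ the residual after \textsc{Reduce} has energy at most $CkP^{1-1/400}$. On any input, \textsc{Reduce} adds $O(s)$ elements to $\supp\chi$ and has load $O(s\log n+k\log n/\sqrt{\log P})$.
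\end{lemma}

\begin{proof}
{\bf Parameters.} We have $T=O(\log\log P)$ and $\Lambda_{T-1}\le\Gamma^{5/4}$. Hence
$$
\prod_{t<T}\Lambda_t\le\Gamma^{25/4}\qquad\text{and}\qquad\prod_{t<T}S_t\le2^T\Gamma^{25/2+2}\le\Gamma^{16}.
$$
The sequence $s_t\theta_t^2$ is increasing, so for all $t\le T$
\begin{equation}\label{eq:range}
k\le s_t\theta_t^2\le\Gamma^{128}s\theta_0^2\le s_{\max}P^{0.82}.
\end{equation}
Also $\Lambda_{t+1}^2s_{t+1}=\Lambda_t^{-1/2}\cdot\Lambda_t^2s_t$, which gives $B_t=O(2^{-t}s)$. Since $B_t\ge s_t\ge k/P^2$, all calls satisfy~\eqref{eq:admissible}.

{\bf Correctness.} Let $z^t$ be the residual after $t$ rounds. We show by induction that, except with small probability,
\begin{description}
\item[(A)] $\Phi_{\theta_t}(z^t)\le s_t\theta_t^2$;
\item[(B)] $\|z^t\|^2\le(s_t/s)\cdot3000Pk+s_t\theta_t^2$.
\end{description}
Both hold for $t=0$. Assume that they hold for $t$. By {\bf (B)} and~\eqref{eq:range}, $\lambda_F(z^t)\le CP^{-3}k\le s_t\theta_t^2$, so Lemma~\ref{lm:update} applies with $s_t$ and $\theta_t$. The coordinates below $S_t^3\theta_t$ have energy at most $S_t^6\Phi_{\theta_t}(z^t)\le S_t^{-2}s_t\theta_{t+1}^2$. Therefore, for every $\theta'$,
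$$
\E\,\Phi_{\theta'}(z^{t+1})\le C\Lambda_t^{-2}\big(\Phi_{\theta'}(z^t)+s_t\theta_{t+1}^2\big).
$$
By Markov's inequality, with probability at least $1-C/\Lambda_t$,
$$
\Phi_{\theta'}(z^{t+1})\le\frac1{2\Lambda_t}\big(\Phi_{\theta'}(z^t)+s_t\theta_{t+1}^2\big)\qquad\text{for both }\theta'=\theta_{t+1}\text{ and }\theta'=\infty .
$$
By {\bf (A)} we have $\Phi_{\theta_{t+1}}(z^t)\le s_t\theta_{t+1}^2$, so the first case gives {\bf (A)} for $t+1$. The second case gives {\bf (B)} for $t+1$. The failure probabilities sum to at most $0.01$ when $\Lambda_0$ is large.

If all $T$ rounds are run, then $s_T/s\le1/\Gamma$, and the claim follows from {\bf (B)} and~\eqref{eq:range}. If the procedure stops because $s_t<1$, then {\bf (A)} shows that no coordinate of $z^t$ reaches $\theta_t$. In that case $\|z^t\|^2=\Phi_{\theta_t}(z^t)\le s_{\max}P^{0.82}$.

{\bf Load.} We have $\log S_t\ge\log P/(400(t+1)^2)$ and $F=O(\log P)$. The load is therefore
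$$
O\Big(\sum_{t<T}(t+1)^2\Big(B_t\log n+\frac{k\log n}{\log P}\Big)\Big)=O\Big(s\log n+\frac{T^3k\log n}{\log P}\Big),
$$
and $T^3=O(\sqrt{\log P})$. The support grows by at most $\sum_tB_t=O(s)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:trial}}

\paragraph{Proving (1).} Choose $B$ in line~1 so that the factor $C|K|/B$ in Lemma~\ref{lm:est} is at most $1/2$. Let $z^j$ be the residual after $j$ calls in line~2. It equals $x$ outside $K$, so for every $\theta$
\begin{equation}\label{eq:refit}
\E\,\Phi_\theta(z^{j+1})\le\Phi_\theta(x_{\bar K})+\tfrac12\E\,\Phi_\theta(z^j)+CP^{-4}(\E\|z^j\|^2+k).
\end{equation}
Take $\theta=\infty$ first. Since $\|x_{\bar K}\|^2\le\|z^0\|^2\le Pk$, induction gives $\E\|z^j\|^2\le3Pk$ for all $j$. Now take $\theta=\theta_0$. We have $\Phi_{\theta_0}(z^0)\le(k+s^*)\theta_0^2$, and iterating~\eqref{eq:refit} yields
$$
\E\,\Phi_{\theta_0}(z^r)\le(2^{-r}k+2s^*)\theta_0^2+CP^{-3}k\le10^{-3}s\theta_0^2 .
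$$
By Markov's inequality, the assumptions of Lemma~\ref{lm:reduce} hold with probability at least $0.998$. So with probability at least $0.98$ the residual after line~3 has energy at most $CkP^{1-1/400}$.

If $\chi'$ consists of the $k$ largest entries of $\chi$, then $\|\chi-\chi'\|=\err_k(\chi)\le\|x-\chi\|+\err_k(x)$. Thus line~4 preserves the energy bound up to a constant factor. By Lemma~\ref{lm:basic}, {\bf (2)}, with $\theta=\infty$, line~7 then rejects with probability at most $CP^{-1/800}\le0.01$.

\paragraph{Proving (2).} Condition on the vector $\chi$ after line~4, and suppose that $\|z\|^2>P'k$. Let $H$ be the union of $\supp\chi$ and the positions of the $k$ largest entries of $x$. Then $|H|\le2k$ and $\|z_H\|^2\ge\|z\|^2-k\ge\|z\|^2/2$.

Let $v$ be the vector that \textsc{Estimate} would compute for the set $H$ from the measurement in line~6. Lemma~\ref{lm:est} gives $\E\|z_H-v\|^2\le C\|z\|^2/\sqrt{\log P}$. So except with probability $C/\sqrt{\log P}$ we have $\|z_H-v\|\le\|z\|/4$. Then $\|\tilde u\|\ge\|v\|>\|z\|/4$, and line~7 rejects.

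\paragraph{Proving (3).} Line~2 has load $O(rk\log P)$, line~6 has load $O(k\log P)$, and Lemma~\ref{lm:reduce} covers line~3. Line~4 takes $O(k)$ time by linear time selection. The number of calls is at most $r+2T+1$.\hfill$\square$

\section{Sample efficient recovery}\label{sec:recovery}

\begin{algorithm}[h]
\caption{\textsc{SparseFFT}$(\wh x,k,\eps,R)$, with $\mu=1$}\label{alg:main}
\begin{algorithmic}[1]
\State $\chi\gets0$, $i\gets0$, $P_0\gets R^2$
\While{$P_i>P_*$}\Comment{Stage $i$}
\State $d_i\gets\min(i,\log\log P_i)$, $s\gets k2^{-d_i}$
\While{\textsc{Trial}$(\chi,P_i,s)$ rejects}
\State $s\gets\min(2s,s_{\max})$
\EndWhile
\State $\chi\gets$ the accepted vector, $P_{i+1}\gets P_i^{1-1/800}$, $i\gets i+1$
\EndWhile
\State \textsc{Update}$(\chi,B,F,S,\theta)$ with $B=\Theta(k)$ and constants $F,S,\theta$ depending on $\eps$
\State \textbf{return} $\chi$
\end{algorithmic}
\end{algorithm}

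\begin{theorem}\label{thm:load}
With probability at least $9/10$, all of the following hold. Algorithm~\ref{alg:main} returns an $O(k)$-sparse vector satisfying~\eqref{eq:goal}. It makes $O(\log^3b)$ calls to \textsc{HashToBins}, of total load $O(k\log n)$. It spends $O(k\log n)$ time outside these calls.
\end{theorem}

\begin{proof}
Call an acceptance in stage $i$ {\em false} if the accepted vector is not $P_{i+1}$-good. For the analysis, stop the run at the first false acceptance. The zero vector is $P_0$-good, so every trial of stage $i$ in the stopped run starts from a $P_i$-good vector. We will repeatedly use that the numbers $\log P_i$ decrease geometrically and exceed $\log P_*$.

{\bf Number of trials.} Let $s_i^*$ be the value of $s^*$ in stage $i$. By~\eqref{eq:promise}, $s_i^*\le2k$, so $s_{\max}\ge10^4s_i^*$. By Lemma~\ref{lm:trial}, {\bf (1)}, the expected number of trials in stage $i$ is at most $d_i+C$. By Lemma~\ref{lm:trial}, {\bf (2)}, a false acceptance occurs with probability at most
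$$
\sum_i\frac{C\log\log P_i}{\sqrt{\log P_i}}\le0.01
$$
when $P_*$ is large. There are $O(\log b)$ stages, so the expected number of calls is $O(\log^3b)$.

{\bf The guesses sum to $O(k)$.} In stage $i$, the guesses below $10^4s_i^*$ sum to $O(s_i^*)$. Each later guess is accepted with probability at least $9/10$, and a rejection at most doubles it. Hence, given the state at the start of the stage, the guesses have expected sum $O(k2^{-d_i}+s_i^*)$. We have
$$
\sum_ik2^{-d_i}\le k\sum_i(2^{-i}+1/\log P_i)=O(k).
$$

To bound $s_i^*$, recall that $\theta_0^2=P_i^{1/2}$ and split the coordinates outside $K$ into three classes. Those with $|x_f|^2>P_i^2$ number at most $k/P_i$, because $\|x_{\bar K}\|^2\le P_ik$. Those with $|x_f|^2\le P_i^{1/4}$ have total energy at most $kP_i^{1/4}+k$. Therefore
$$
s_i^*\le N_i+3kP_i^{-1/4},\qquad\text{where }N_i=\big|\{f:P_i^{1/4}<|x_f|^2\le P_i^2\}\big| .
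$$
A coordinate $f$ is counted in $N_i$ only if $\log|x_f|\le\log P_i<8\log|x_f|$. This holds for $O(1)$ values of $i$, and only if $|x_f|>1$, which is true for at most $2k$ coordinates. So $\sum_iN_i=O(k)$ and $\sum_is_i^*=O(k)$.

{\bf Load and time.} In stage $i$ we have $\log(2+k/s)\le d_i+2$. By Lemma~\ref{lm:trial}, {\bf (3)}, the expected load of all stages is
$$
O\Big(k\log n+k\log n\sum_i\frac{\log\log P_i}{\sqrt{\log P_i}}+k\sum_i(i+1)^2\log P_i\Big).
$$
The first sum is $O(1)$ and the second is $O(\log R)$, so the total is $O(k\log n)$. Line~9 adds $O(k\log n)$. The same bounds hold for the expected time outside \textsc{HashToBins}. By Markov's inequality, the three resource bounds hold together with probability at least $0.97$.

{\bf Cleanup.} If there is no false acceptance, then $\chi$ is $P_*$-good before line~9. Choose a large power of two $S$. Set $\theta^2=\eps/(4S^6)$ and $s=2P_*k/\theta^2$, and let $B$ be the least power of two that is at least $Ss$. Lemma~\ref{lm:update} applies with $\theta'=\infty$, and
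$$
\E X\le CP_*k\,(1/S+S^44^{-F})\le\eps k/200
$$
if first $S$ and then $F$ are sufficiently large constants. Thus $X\le\eps k/2$ with probability at least $0.99$. The part of $z$ outside $\supp\chi$ and the $k$ largest entries of $x$ has energy at most $\err_k^2(x)$. Hence
$$
\|z_{\bar A}\|^2\le\err_k^2(x)+2kS^6\theta^2=\err_k^2(x)+\eps k/2 .
$$
This proves~\eqref{eq:goal}. The failure probabilities add up to at most $0.05$.
\end{proof}

We abort the algorithm as soon as it exceeds one of the resource bounds, so that these bounds hold on every run.

\section{Time efficient implementation}\label{sec:impl}

A vector of $m$ Gaussian integers of $O(p)$ bits each can be {\em packed} into $O(1+mp/w)$ words. Real and imaginary parts are stored with a fixed bias in fields of $O(p)$ bits, with spare bits to absorb carries. Packing and unpacking take $O(m)$ time. By standard word operations (see e.g.~\cite{FW93}), each of the following takes $O(1+mp/w)$ time:
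\begin{itemize}
\item adding or concatenating two vectors;
\item multiplying a vector by an $O(p)$-bit scalar;
\item dividing all entries by a power of two, rounding down;
\item testing whether some real or imaginary part exceeds a threshold in absolute value.
\end{itemize}
Our packed vectors have length $O(\log n)$, so the masks can be prepared once in $O(\log n)$ time.

\subsection{Power sums}

\begin{lemma}\label{lm:power}
Let $m'\le m=O(p)$. Given nodes $y_1,\dots,y_{m'}\in\C$ with $|y_i|\le e^{4\pi}$ and weights $c_1,\dots,c_{m'}\in\C$, the sums $\sum_ic_iy_i^v$ for $0\le v<m$ can be computed, each to within $2^{-p}\max_i|c_i|$,
\begin{description}
\item[(i)] in time $O(m\log^4p)$ using only short numbers; or
\item[(ii)] in time $O(m+m'p^2/w)$, after $O(m'(\log p+p^2/w))$ preprocessing that depends only on the nodes.
\end{description}
\end{lemma}

\begin{proof}
Scale the weights so that $\max_i|c_i|=1$.

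For {\bf (i)} we use the classical generating function method. Let $\rho=1/(4e^{4\pi}m)$. We work in $\C[Z]/(Z^m)$ with the $\ell_1$ norm of the coefficients, which is submultiplicative. The coefficient of $Z^v$ in $\sum_ic_i/(1-\rho y_iZ)$ is $\rho^v$ times the desired sum. Add the fractions along a balanced binary tree. Every numerator has norm at most $2m$, and every denominator $Q$ satisfies $\|1-Q\|_1\le e^{1/4}-1<1/2$. Since $1-Q$ has no constant term, at the root we can use
$$
Q^{-1}=\prod_{j<\lceil\log m\rceil}\big(1+(1-Q)^{2^j}\big).
$$
The computation has $O(\log p)$ layers. Each layer multiplies polynomials of total degree $O(m)$ and norm $O(m)$, so it amplifies errors by a factor of $O(m)$. The final division by $\rho^v$ amplifies them by $2^{O(p\log p)}$. Hence $O(p\log p)$ bits per coefficient suffice. Split each coefficient into $O(\log p)$ pieces of $p$ bits, and multiply the resulting integer polynomials pairwise by the ordinary FFT on short numbers. A layer then costs $O(m\log^3p)$.

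For {\bf (ii)}, preprocess each node into a packed fixed point approximation of $(1,y_i,\dots,y_i^{m-1})$. This is done by doubling: multiply the first $2^j$ entries by $y_i^{2^j}$ and append the result. It takes $O(\log p+p^2/w)$ time per node. All entries and the total amplification of errors are bounded by $2^{O(m)}$, so $O(p)$ bits suffice. Given the weights, round them to $O(p)$ bits, form the linear combination of the packed vectors, and unpack it.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:hash}}

Fix a shift $\tau$. Put $\alpha_f=(\sigma f\bmod n)/n$ and $c_f=\chi_f\omega^{f\tau}$. We first approximate
$$
\wh\chi(\tau+\sigma t)=\sum_fc_f\,\ee(t\alpha_f),\qquad|t|\le W .
$$
Let $M$ be the least power of two that is at least $4W+k$. We claim that the errors $\eta_t$ can be made to satisfy
\begin{equation}\label{eq:eta}
\E\sum_{|t|\le W}|\eta_t|^2=O(2^{-p}M\|\chi\|^2).
\end{equation}
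If $M\le p$, this is one instance of Lemma~\ref{lm:power} with $m=O(M)$, nodes $\ee(\alpha_f)$ and weights $c_f\ee(-W\alpha_f)$. So assume $M>p$, in which case $p$ divides $M$.

\paragraph{Gridding.} Let $\phi(y)=e^{-\pi y^2/p}$, $\psi(\zeta)=\sqrt p\,e^{-\pi p\zeta^2}$ and $y_f=M\alpha_f$. Poisson summation gives
$$
\sum_{v\in\Z}\phi(v-y_f)\,\ee(v\zeta)=\sum_{j\in\Z}\psi(\zeta-j)\,\ee(y_f(\zeta-j)).
$$
Take $\zeta=t/M$, so that $|\zeta|\le1/4$. The term $j=0$ is $\psi(\zeta)\ee(t\alpha_f)$. Moreover $\psi(\zeta)\ge e^{-\pi p/16}$ and $\psi(\zeta-j)/\psi(\zeta)\le e^{-\pi pj^2/2}$.

Divide $\supp\chi$ into groups according to the value of $\lfloor y_f/p\rfloor$. For group $g$ let $v_g=(g-1)p$ and $I_g=\{v_g,\dots,v_g+3p-1\}$. If $f$ is in group $g$ and $v\notin I_g$, then $|v-y_f|\ge p$. It follows that
\begin{equation}\label{eq:grid}
\Big|\frac1{\psi(t/M)}\sum_{v\in I_g}\phi(v-y_f)\,\ee(vt/M)-\ee(t\alpha_f)\Big|=O(2^{-p}).
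\end{equation}
Form $a\in\C^M$ by adding $c_f\phi(v-y_f)$ to $a_{v\bmod M}$, for every group $g$, every $f$ in it and every $v\in I_g$. Our approximation is $\psi(t/M)^{-1}\sum_va_v\ee(vt/M)$, which takes one dense transform.

To compute $a$, write $v=v_g+v'$ and $y_f=v_g+y'_f$, where $0\le v'<3p$ and $p\le y'_f<2p$. Then
$$
c_f\,\phi(v-y_f)=\phi(v')\cdot\big(c_f\,\phi(y'_f)\big)\cdot\big(e^{2\pi y'_f/p}\big)^{v'}.
$$
Split each group into chunks of at most $p$ elements, with $O(M/p)$ chunks in all. The contribution of a chunk is an instance of Lemma~\ref{lm:power} with $m=3p$, followed by multiplication by $\phi(v')\le1$. The nodes do not depend on $\tau$, so they are preprocessed once per call.

\paragraph{Accuracy.} The error in~\eqref{eq:grid} does not depend on $\tau$. By orthogonality over $\tau$, it contributes $O(4^{-p}\|\chi\|^2)$ to each $\E|\eta_t|^2$.

For the rounding errors, let $Y$ be the sum over the groups of the squared $\ell_1$ norm of $\chi$ on the group. By Lemma~\ref{lm:pair}, the group containing a given $f$ has expected size at most $1+4p\|\chi\|_0/M=O(p)$. The Cauchy--Schwarz inequality then gives $\E Y=O(p\|\chi\|^2)$.

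Each entry of $a$ receives contributions from at most three pairs $(g,v)$, so $\|a\|^2\le9pY$. In the same way, the error in $a$ caused by Lemma~\ref{lm:power} has squared norm at most $4^{-p}\cdot9pY$. After the dense transform and the division by $\psi$, the total squared rounding error is $O(e^{\pi p/8}4^{-p}MpY)$. Since $p^2e^{\pi p/8}=O(2^p)$, this proves~\eqref{eq:eta}.

\paragraph{The measurement.} Subtract these values from the samples $\wh x(\tau+\sigma t)$, multiply by $g_t$, and add up the terms in each residue class of $t$ modulo $B$. By~\eqref{eq:u}, a dense transform of length $B$ now yields $\tilde u$.

The linear map from $(\wh z(\tau+\sigma t))_{|t|\le W}$ to $u$ has squared operator norm $O(F/B)$, since $|g_t|\le2/B$ and each residue class has $O(F)$ terms. Also $\E|\wh z(\tau+\sigma t)|^2=\|z\|^2$. Thus
$$
\E\|\Delta\|^2=O\big(2^{-p}(FM/B)\|\chi\|^2+4^{-p}F^2\|z\|^2\big).
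$$
We have $\|\chi\|^2\le2\|z\|^2+2R^2k$. By~\eqref{eq:admissible}, $M/B=O(F+R^4)$ and $4^F=R^{O(1)}$. So the right-hand side is at most $\lambda_F(z)/\log n$ when $p/b$ is a sufficiently large constant.

\paragraph{Runtime.} Apart from the dense transforms and Lemma~\ref{lm:power}, each shift costs $O(M)=O(FB+k)$. The two parts of Lemma~\ref{lm:power} give the bounds {\bf (i)} and {\bf (ii)}.\hfill$\square$

\subsection{Dense transforms}

\begin{lemma}\label{lm:dense}
A dense transform of length $M\le n^{O(1)}$ can be computed in time {\bf (i)} $O(M(1+p\log M/w))$, and also in time {\bf (ii)} $O(M\log^{1/(1+\kappa)}n)$.
\end{lemma}

\begin{proof}
We may assume $M\ge4$.

For {\bf (i)}, write $M=M_1M_2$ with powers of two $M_1\le M_2\le2M_1$, and view the input as an $M_1\times M_2$ matrix. The Cooley--Tukey factorization consists of transforms of the columns, a multiplication by roots of unity, and transforms of the rows. Let $q$ be the largest power of two that is at most $\min(M_1,\log M)$, so that $q=\Theta(\log M)$. In each of the two phases we process $q$ transforms side by side. The data then form $M/q$ vectors of length $q$, and each of the $\log M$ levels applies $2\times2$ unitary matrices to pairs of vectors. The work between the phases takes $O(M)$ time.

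Scale the input to have norm $2^{3p}\sqrt M$, and round it to Gaussian integers. Round matrix entries to multiples of $2^{-3p}$, and round the data to Gaussian integers after every level. As long as the norm is at most $2^{3p+1}\sqrt M$, each level introduces an error of norm $O(\sqrt M)$. The exact levels are unitary, so the accumulated error is $O(\sqrt M\log M)\le2^{2p}\sqrt M$. This maintains the bound on the norm and gives relative error at most $2^{-p}$.

Individual entries may be too large to pack. Call a vector {\em heavy} if one of its real or imaginary parts exceeds $q2^{3p}$ in absolute value. By the bound on the norm, each level has at most $4M/q^2$ heavy vectors. We keep heavy vectors unpacked and all others packed. A pair of packed vectors is processed, and its outputs are tested for heaviness, in $O(1+qp/w)$ time. A pair with a heavy input or output costs $O(q)$. Each level therefore costs $O(M/q+Mp/w)$, which proves {\bf (i)}.

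For {\bf (ii)}, use the ordinary FFT if $\log M\le\log^{1/(1+\kappa)}n$. Otherwise we reduce to integer multiplication, as in~\cite{Sch82}. Bluestein's identity $2vt=v^2+t^2-(v-t)^2$ turns the transform into a convolution of length $O(M)$, preceded and followed by multiplications by roots of unity. Scale and round both sequences to Gaussian integers of $O(\log n)$ bits. Kronecker substitution reduces their exact convolution to $O(1)$ products of integers with $N=O(M\log n)$ bits, and here $\log N=O(\log M)$.

We simulate the multiplication machine by table lookup, as in~\cite{HPV75}. Divide its tapes into blocks of $l=\lceil c\log M\rceil$ cells, for a small constant $c>0$. The next $l$ steps are determined by the state, the offsets of the heads within their blocks, and the three blocks around each head. The table of outcomes has $O(\sqrt M)$ entries and is built in $O(M)$ time. The simulation, including input and output, takes time
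$$
O(N\log^{1-\kappa}N/l)=O(M\log n/\log^\kappa M)=O(M\log^{1/(1+\kappa)}n).\qedhere
$$
\end{proof}

\subsection{Proofs of the main theorems}

By Theorem~\ref{thm:load} and Lemma~\ref{lm:hash}, Algorithm~\ref{alg:main} is correct and reads $O(k\log n)$ samples. Its dense transforms have total length $O(k\log n)$, and by~\eqref{eq:admissible} each has length $M=O(k\log R)$.

\begin{proofof}{Theorem~\ref{thm:reduction}}
By Lemma~\ref{lm:hash}, {\bf (i)}, the work outside the dense transforms is $O(k\log n\log^4b)$.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:main}}
Use Lemma~\ref{lm:hash}, {\bf (ii)}, and Lemma~\ref{lm:dense}, {\bf (i)}. Since $\log M=O(\log k+\log b)$ and there are $O(\log^3b)$ calls, the runtime is
$$
O\Big(k\log n\Big(1+\frac{b^2+b\log k}{w}\Big)+k\log^4b\Big).
$$
The last term is $O(k\log n)$ because $b=O(\log n)$.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:all}}
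Apply Theorem~\ref{thm:reduction}. With Lemma~\ref{lm:dense}, {\bf (i)}, and $w\ge\log n$, the dense transforms cost
$$
O(k\log n+kb\log(kb))=O(k\log k\log R+k\log n\log\log n).
$$
With Lemma~\ref{lm:dense}, {\bf (ii)}, they cost $O(k\log^{2-\kappa/2}n)$, since $1/(1+\kappa)\le1-\kappa/2$. In both cases the remaining work is $O(k\log n(\log\log n)^4)$.
\end{proofof}

\appendix

\section{Proof of Lemma~\ref{lm:filter}}\label{app:filter}

Let $Z$ be a centered Gaussian with standard deviation $1/(8B\sqrt F)$, and let
$$
G^\infty(\alpha)=\Pr\big[\,|\alpha+Z|_\circ\le3/(4B)\,\big].
$$
The Fourier coefficients of $G^\infty$ are the values at the integers of
$$
g(t)=\frac{\sin(3\pi t/(2B))}{\pi t}\,e^{-\pi^2t^2/(32FB^2)} .
$$
If $|\alpha|_\circ\le1/(2B)$, then $1-G^\infty(\alpha)\le\Pr[|Z|\ge1/(4B)]\le e^{-2F}\le2^{-F-1}$. If $y=B|\alpha|_\circ\ge1$, then $G^\infty(\alpha)\le\Pr[|Z|\ge y/(4B)]\le e^{-2Fy^2}\le2^{-F-1}/y$.

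Let $g_t=g(t)$ for $|t|\le W=C_1FB$, where $C_1$ is a large integer. Let $r_t=g(t)\mathbf 1_{|t|>W}$ be the discarded sequence. For real $t$ with $|t|\ge W$,
$$
|g(t)|\le\frac2Be^{-C_1|t|/(4B)},\qquad|g'(t)|\le\frac C{B^2}\Big(1+\frac{|t|}{FB}\Big)e^{-C_1|t|/(4B)} .
$$
For large $C_1$ these bounds give $\sum_t|r_t|\le2^{-F-1}$ and $\sum_t|r_{t+1}-r_t|\le2^{-F-1}/B$. Summation by parts and the inequality $|1-\ee(\alpha)|\ge4|\alpha|_\circ$ yield
$$
|G(\alpha)-G^\infty(\alpha)|\le2^{-F-1}\min\{1,1/(B|\alpha|_\circ)\}.
$$
All three properties follow.\hfill$\square$

\section{Proof of Lemma~\ref{lm:code}}\label{app:code}

If $D\le S$, take $a=1$ and $\beta_1=1$, and round $y_1$ to the nearest multiple of $1/D$.

Now let $D>S$, and let $a=C_2\lceil\log D/\log S\rceil$ for a large integer $C_2$. Call $\beta_1,\dots,\beta_a$ {\em separating} if for every nonzero $r\in\Z_D$ at least $a/4$ indices $i$ satisfy $|\beta_ir/D|_\circ>2/S$. Choose the $\beta_i$ independently and uniformly from $\Z_D$. If $r$ has order $o\ge2$, then $\beta_ir/D$ is uniform on the multiples of $1/o$ modulo $1$. Hence
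$$
\Pr\big[\,|\beta_ir/D|_\circ\le2/S\,\big]\le\pi_o:=1/o+4/S\le\min\{0.6,\ \min(o,S)^{-1/2}\}.
$$
By the relative entropy form of the Chernoff bound, this happens for more than $3a/4$ indices with probability at most $\pi_o^{ca}$, for an absolute constant $c>0$. Since $o\le D$, this is at most $o^{-3}$ when $C_2$ is large. There are $o/2$ elements of order $o$, so the sequence is separating with probability at least $5/6$. We resample until it is, checking each sample in $O(aD)$ time.

The decoder rounds each $y_i$ to the nearest multiple $y'_i$ of $1/S$. It returns an $r$ for which fewer than $a/8$ indices violate $|y'_i-\beta_ir/D|_\circ\le1/S$. Under the assumption of the lemma the correct value qualifies. No other value does, since the difference of two qualifying values would contradict separation. There are $S^a\le D^{2C_2}$ possible rounded inputs, so all answers can be tabulated in $O(D^C)$ time. A lookup takes $O(a)$ time.\hfill$\square$

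\begin{thebibliography}{GGIMS02}
\bibitem[BFN21]{BFN21} K. Bringmann, N. Fischer and V. Nakos. Sparse nonnegative convolution is equivalent to dense nonnegative convolution. STOC 2021.
\bibitem[CL26]{CL26} M. Cheraghchi and J. Lyu. A nonadaptive sparse Fourier transform in every dimension. arXiv:2611.25334, 2026.
\bibitem[CT06]{CT06} E. Cand\`es and T. Tao. Near-optimal signal recovery from random projections: universal encoding strategies? IEEE Trans. Inform. Theory, 2006.
\bibitem[DIPW10]{DIPW10} K. Do Ba, P. Indyk, E. Price and D. Woodruff. Lower bounds for sparse recovery. SODA 2010.
\bibitem[DR93]{DR93} A. Dutt and V. Rokhlin. Fast Fourier transforms for nonequispaced data. SIAM J. Sci. Comput., 1993.
\bibitem[FN25]{FN25} N. Fischer and V. Nakos. $\ell_2/\ell_2$ sparse recovery via weighted hypergraph peeling. FOCS 2025.
\bibitem[FW93]{FW93} M. Fredman and D. Willard. Surpassing the information theoretic bound with fusion trees. J. Comput. System Sci., 1993.
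\bibitem[GGIMS02]{GGIMS02} A. Gilbert, S. Guha, P. Indyk, S. Muthukrishnan and M. Strauss. Near-optimal sparse Fourier representations via sampling. STOC 2002.
\bibitem[GL89]{GL89} O. Goldreich and L. Levin. A hard-core predicate for all one-way functions. STOC 1989.
\bibitem[GL04]{GL04} L. Greengard and J.-Y. Lee. Accelerating the nonuniform fast Fourier transform. SIAM Review, 2004.
\bibitem[GMS05]{GMS05} A. Gilbert, S. Muthukrishnan and M. Strauss. Improved time bounds for near-optimal sparse Fourier representations. SPIE Wavelets XI, 2005.
\bibitem[HIKP12]{HIKP12} H. Hassanieh, P. Indyk, D. Katabi and E. Price. Nearly optimal sparse Fourier transform. STOC 2012. arXiv:1201.2501.
\bibitem[HPV75]{HPV75} J. Hopcroft, W. Paul and L. Valiant. On time versus space and related problems. FOCS 1975.
\bibitem[IK14]{IK14} P. Indyk and M. Kapralov. Sample-optimal Fourier sampling in any constant dimension. FOCS 2014.
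\bibitem[IKP14]{IKP14} P. Indyk, M. Kapralov and E. Price. (Nearly) sample-optimal sparse Fourier transform. SODA 2014.
\bibitem[Ind98]{Ind98} P. Indyk. Faster algorithms for string matching problems: matching the convolution bound. FOCS 1998.
\bibitem[Kap16]{Kap16} M. Kapralov. Sparse Fourier transform in any constant dimension with nearly-optimal sample complexity in sublinear time. STOC 2016.
\bibitem[Kap17]{Kap17} M. Kapralov. Sample efficient estimation and recovery in Sparse FFT via isolation on average. FOCS 2017.
\bibitem[Man95]{Man95} Y. Mansour. Randomized interpolation and approximation of sparse polynomials. SIAM J. Comput., 1995.
\bibitem[OAI26]{OAI26} OpenAI. Integer multiplication below $n\log n$. Preprint, github.com/openai/math, September 2026.
\bibitem[Sch82]{Sch82} A. Sch\"onhage. Asymptotically fast algorithms for the numerical multiplication and division of polynomials with complex coefficients. EUROCAM 1982.
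\end{thebibliography}

\end{document}
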